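\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Lifshitz exponents of alloy-type models]{The possible Lifshitz exponents\\ of sign-indefinite alloy-type models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
\medskip
{\sl We classify the Lifshitz exponents which can occur at the bottom $E_0$ of the spectrum of an alloy-type random Schr\"odinger operator in dimension $d\ge2$, when the compactly supported single site potential may change sign. The limit points of $\log|\log N(E)|/|\log(E-E_0)|$ always form a closed subinterval of $[0,d/2]$. Every such interval arises from a smooth single site potential, with uniform or with Bernoulli couplings. Thus the Lifshitz exponent can be any real number between $0$ and $d/2$, and it can fail to exist.}

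\section{Introduction}

The alloy-type model is the random Schr\"odinger operator
\begin{equation}\label{eq:model}
H_\omega=-\Delta+V_\omega,\qquad V_\omega(x)=\sum_{n\in\Z^d}\omega_n\,u(x-n),
\end{equation}
in $L^2(\R^d)$. The single site potential $u$ is real, bounded and compactly supported. The couplings $\omega_n$ are independent with a common distribution $\mu$ on $[0,1]$. We always assume that, for some $c>0$ and $\kappa\ge0$,
\begin{equation}\label{eq:mu}
\mu([0,\varepsilon])\ge c\varepsilon^\kappa\quad\mbox{and}\quad\mu([1-\varepsilon,1])\ge c\varepsilon^\kappa\qquad(0<\varepsilon\le1).
\end{equation}
This covers the uniform distribution and all non-trivial Bernoulli distributions.

Let $E_0$ be the minimum of the almost sure spectrum and $N(E)$ the integrated density of states (IDS). According to Lifshitz, a state with energy $E$ near $E_0$ needs a favorable region of diameter $(E-E_0)^{-1/2}$, and the probability of such a region is exponentially small in its volume. This predicts that
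\begin{equation}\label{eq:gamma}
\gamma(E):=\frac{\log|\log N(E)|}{|\log(E-E_0)|}
\end{equation}
tends to $d/2$ as $E\downarrow E_0$. The limit, if there is one, is the {\it Lifshitz exponent}. For $u\ne0$ of one sign the prediction is a theorem \cite{KS,Mez}, see also the survey \cite{KM}.

Much less is known if $u$ changes sign, since $H_\omega$ is then not monotone in the couplings. Klopp and Nakamura \cite{KN1,KN2} treated reflection symmetric $u$ supported in one unit cell. They found the exponent $d/2$ under a non-degeneracy condition. In the degenerate case they found either $\liminf\gamma(E)\ge1/2$ or the behavior $N(E)\asymp(E-E_0)^{d/2}$ of the free Laplacian. Shen \cite{Shen}, again for $u$ supported in one cell, obtained the lower bounds $d/2$ and $1/2$ with the symmetry replaced by conditions on certain Robin eigenvalues. For general $u$ it has remained open whether the Lifshitz exponent exists and which values it can take. Other exponents are known for long range $u$, for distributions violating (\ref{eq:mu}) and at degenerate internal band edges \cite{KM,KW}. In the present setting, to our knowledge, only the values $d/2$ and $0$ have been found.

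Here we answer both questions for $d\ge2$. The limit points of $\gamma(E)$ form a closed subinterval of $[0,d/2]$, and there is no other restriction, even if $u$ is smooth and small. For instance, there is a three-dimensional model with uniformly distributed couplings and Lifshitz exponent $\sqrt2$, and another one in which $\gamma(E)$ oscillates between $0$ and $3/2$. The precise statements are in Section~\ref{sec2}.

The construction has two parts. In Section~\ref{sec3} we show that a single function $u$ can enforce an arbitrary finite system of local rules on the couplings, and can make the zero-energy solution grow and decay as the rules dictate. In Section~\ref{sec4} we choose the rules and prove a Faber--Krahn inequality for them. The two parts are combined in Section~\ref{sec5}, and Section~\ref{sec6} lists some remaining questions.

\section{Which Lifshitz exponents occur} \label{sec2}

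Let $H^D_{\omega,\Lambda}$ be the Dirichlet restriction of $H_\omega$ to a cube $\Lambda$ with integer corners. We use the standard formula \cite{KM,PF}
\begin{equation}\label{eq:ids}
N(E)=\lim_{|\Lambda|\to\infty}\frac{\E\tr\chi_{(-\infty,E]}(H^D_{\omega,\Lambda})}{|\Lambda|}=\sup_\Lambda\frac{\E\tr\chi_{(-\infty,E]}(H^D_{\omega,\Lambda})}{|\Lambda|},
\end{equation}
and write $\cL(u,\mu)$ for the set of limit points of $\gamma(E)$ as $E\downarrow E_0$. For comparison we recall the two known types of behavior.

\begin{proposition}[Klopp and Nakamura \cite{KN1}]
Let $u$ be supported in $(-\frac12,\frac12)^d$ and even in each variable. If the lowest Neumann eigenvalue of $-\Delta+u$ on this cube is not zero, then $\cL(u,\mu)=\{d/2\}$. There is also a non-zero $u$ of this kind, with vanishing Neumann eigenvalue, such that $\cL(u,\mu)=\{0\}$ for Bernoulli couplings.
\end{proposition}

Our first theorem collects what is true without any assumption on the shape of $u$. It is elementary. The upper bound $d/2$ was proven in \cite{KN1} for models in which a periodic configuration attains $E_0$.

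\begin{theorem}\label{thm1}
For every bounded, compactly supported $u$ and every $\mu$ satisfying (\ref{eq:mu}), the set $\cL(u,\mu)$ is a non-empty closed subinterval of $[0,d/2]$.
\end{theorem}

The main result is the converse.

\begin{theorem}\label{thm2}
Let $d\ge2$, let $\mu$ satisfy (\ref{eq:mu}), and let $0\le\gamma_2\le\gamma_1\le d/2$ and $\eta>0$. Then there is $u\in C_c^\infty(\R^d)$ with $\sum_n|u(x-n)|\le\eta$ for all $x$, such that $E_0=0$ and
\[
\cL(u,\mu)=[\gamma_2,\gamma_1].
\]
\end{theorem}

The mechanism is the following. In Lifshitz' picture a state confined to a cube of side $w$ has energy $w^{-2}$. Suppose instead that the zero-energy solution is flat on the cube and decays by a factor $e^{-\Phi}$ across a thin layer around it. Cutting it off outside the layer costs only the energy $w^{-1}e^{-2\Phi}$, while the probability is still governed by the volume $w^d$. If $e^{2\Phi}=w^\theta$ with $\theta\ge1$, this leads to the exponent $d/(1+\theta)$. Our local rules measure $w$ and permit a prescribed amount of decay, depending on $w$. Most of the work goes into realizing such rules with a potential which is linear in the couplings, and into showing that configurations which break the rules do no better.

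Several ingredients have been used before. Potentials $\Delta\varphi/\varphi$ with $\varphi$ constant outside a compact set are the basis of the second example of \cite{KN1} quoted above. Exponentially small eigenvalues were obtained by joining rescaled cell ground states and cutting them off by Baker, Loss and Stolz \cite{BLS}, for the one-dimensional displacement model. Our test function in Section~\ref{sec5} is of this type. The encoding of Turing machines by local rules comes from the theory of tilings \cite{Berger,Robinson}. It has been used to realize prescribed growth rates of subshifts \cite{HM,Meyerovitch}, to produce non-convergence of Gibbs states \cite{CH}, and in many-body spectral theory \cite{CPW}.

Below all functions are real, and $c$, $C$ denote positive constants which may change from line to line.

\section{Single site potentials which enforce local rules} \label{sec3}

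We write $U(g)=\Delta g+|\nabla g|^2$, so that $(-\Delta+U(g))e^g=0$. Note that
\begin{equation}\label{eq:add}
U(g+\tilde g)=U(g)+U(\tilde g)\quad\mbox{if}\quad\nabla g\cdot\nabla\tilde g=0.
\end{equation}
For a vector field $X$ which is bounded together with its first derivatives, integration by parts gives
\begin{equation}\label{eq:square}
\int|\nabla\phi|^2+(\dv X+|X|^2)\phi^2=\int|\nabla\phi-X\phi|^2,\qquad\phi\in H^1(\R^d).
\end{equation}

A {\it rule system} consists of a finite alphabet $T$, a set of permitted patterns in $T^{\{-1,0,1\}^d}$, and functions $s_1,\dots,s_d:T\to\R$, called {\it steps}. Given letters $t(m)$, $m\in\Z^d$, we say that the rules hold at $m$ if the pattern centered at $m$ is permitted, and we write $s_i(m)=s_i(t(m))$. We require that the rules at $m$ imply
\begin{equation}\label{eq:straight}
s_i(m\pm e_j)=s_i(m)\qquad(j\ne i).
\end{equation}
A {\it patch} is a set $\cC\subset\Z^d$ with letters on $\cC+\{-1,0,1\}^d$ such that the rules hold at all sites of $\cC$. We also admit {\it blank} patches, which carry no letters and have all steps equal to zero. For $\psi\in\ell^2(\cC)$ we set $\psi=0$ and $s_i=0$ off $\cC$ and define
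\[
D_i\psi(m)=\psi(m+e_i)-e^{s_i(m)}\psi(m),\qquad\cE(\psi)=\sum_{m\in\Z^d}\sum_{i=1}^d(D_i\psi(m))^2.
\]
We think of $D_i\psi(m)$ as belonging to the edge from $m$ to $m+e_i$.

\begin{proposition}\label{prop:sim}
Let $d\ge2$. For every rule system and all $p,\eta\in(0,1)$ there are $M\in\N$, $C<\infty$ and $u\in C_c^\infty(\R^d)$ with $\sum_n|u(\cdot-n)|\le\eta$ such that the following holds.

(a) $H_\sigma\ge0$ for all $\sigma\in\{0,1\}^{\Z^d}$.

(b) Let $t\in T^{\Z^d}$ have steps $s_i(m)=\Psi(m_i+1)-\Psi(m_i)$ for some $\Psi:\Z\to\R$, and let the rules hold on $[a-4,b+4]^d$, where $a<b$ are integers. Then there are $\sigma\in\{0,1\}^{\Z^d}$ and a smooth $F$ such that, on $(Ma,Mb)^d$,
\[
V_\sigma=U(F)\quad\mbox{and}\quad\Big|F(x)-\sum_i\Psi(\lfloor x_i/M\rfloor)\Big|\le C.
\]

(c) Let $0<\lambda\le1\le v$, and suppose that $\cE(\psi)\ge\lambda\|\psi\|^2$ on all patches, blank or not, with at most $v$ sites. Then the IDS $N_p$ for Bernoulli couplings with mean $p$ satisfies $N_p(\lambda/C)\le Ce^{-v}$.
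\end{proposition}

We prepare the proof with three lemmas. The first gives a potential, linear in finitely many couplings, which penalizes exactly the patterns outside a given set.

\begin{lemma}\label{lem:penalty}
Let $W$ be a finite set, $0\in\cA\subset\{0,1\}^W$, $B$ an open ball and $\eta>0$. There are functions $q_k$, $k\in W$, and $g_\sigma$, $P_\sigma$, $\sigma\in\{0,1\}^W$, all in $C_c^\infty(B)$, such that
\[
\sum_k\sigma_kq_k=U(g_\sigma)+P_\sigma,\qquad\sum_k\|q_k\|_\infty\le\eta,\qquad\|\nabla g_\sigma\|_\infty\le\eta,
\]
where $P_\sigma\ge0$, and $P_\sigma\equiv0$ if and only if $\sigma\in\cA$.
\end{lemma}

\begin{proof}
All functions will be radial about the center of $B$. Reserve disjoint spherical shells in $B$, one for each non-empty $I\subset W$. In the shell of $I$ choose smooth compactly supported functions $f_{I,k}$, $k\in I$, whose gradients have disjoint supports and which all equal a small constant $a>0$ on a thinner shell. Let $b_I\ge0$ be a smooth function with integral $1$ supported in this thinner shell. Put $f_k=\sum_{I\ni k}f_{I,k}$ and $f_\sigma=\sum_k\sigma_kf_k$. By (\ref{eq:add}), $U(f_\sigma)=\sum_k\sigma_kU(f_k)$. Pick $k(I)\in I$ and set, with real parameters $t_I$ and $\tau$,
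\[
q_k=U(f_k)+\sum_{I:\,k(I)=k}t_Ib_I,\qquad P_\sigma=\tau\,1_{\sigma\notin\cA}\,b_W.
\]
Let $\psi_\sigma$ be the radial solution of $\Delta\psi=(\sum_k\sigma_kq_k-P_\sigma)\psi$ which equals $1$ near the center. Then $\psi_0=1$, and $\psi_\sigma=e^{f_\sigma}$ if all parameters vanish. By Green's identity,
\[
\int_{\partial B}\partial_r\psi_\sigma=\int_B\Big(\sum_It_I\sigma_{k(I)}b_I-P_\sigma\Big)\psi_\sigma e^{f_\sigma}.
\]
The derivative of this flux with respect to $t_I$, at vanishing parameters, is
\[
\sigma_{k(I)}\prod_{k\in I}e^{2a\sigma_k}=e^{2a}\sigma_{k(I)}\prod_{k\in I\setminus\{k(I)\}}\big(1+(e^{2a}-1)\sigma_k\big).
\]
These polynomials arise from the monomials $\prod_{k\in I}\sigma_k$, $I\ne\emptyset$, by an invertible triangular transformation. Hence they form a basis of the functions on $\{0,1\}^W\setminus\{0\}$. By the implicit function theorem, for small $\tau>0$ there are small $t_I$ for which all fluxes vanish. Then $\psi_\sigma$ is positive, and it is constant near $\partial B$. We take $g_\sigma=\log(\psi_\sigma/\psi_\sigma|_{\partial B})$. The norm bounds hold if first $a$ and then $\tau$ is small.
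\end{proof}

The second lemma builds a wall, across which the zero-energy solution is multiplied by $e^\delta$, from pieces which individually have no effect outside their supports.

\begin{lemma}\label{lem:wall}
There are compact boxes $K_1,\dots,K_\nu\subset(-\frac18,\frac18)\times(-1,1)^{d-1}$, with all sides shorter than $1$, such that for every sufficiently small $\delta\in\R$ one can find smooth $\varphi_k$ supported in $K_k$ and $y\in C_c^\infty(-\frac18,\frac18)$ with
\[
\sum_{k=1}^\nu\ \sum_{l\in\{0\}\times\Z^{d-1}}U(\varphi_k)(x-l)=y'(x_1)+y(x_1)^2,\qquad\int y=\delta.
\]
Moreover, $\varphi_k\to0$ in $C^2$ and $y\to0$ in $C^1$ as $\delta\to0$.
\end{lemma}

\begin{proof}
We first find a finite family of smooth functions $\chi$ on $\R/\Z$, each vanishing on an open arc, such that $\sum\chi=1$ and both $\sum\chi^2$ and $\sum\chi'^2$ are constant. Start from a partition of unity $\chi_1,\chi_2$ by functions vanishing on arcs. Add pairs $\pm\chi$ of bump functions until the derivatives have no common zero. If $\varsigma$ is the sum of all squares so far, add the two pairs
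\[
\pm\chi_j\Big(\frac{1+\max\varsigma-\varsigma}{2(\chi_1^2+\chi_2^2)}\Big)^{1/2},\qquad j=1,2.
\]
The family now defines a closed immersed curve in the intersection of a hyperplane and a sphere. Reparametrizing it with constant speed gives the third condition.

Taking tensor products, we get periodic functions $\chi(x')$ on $\R^{d-1}$ with $\sum\chi=1$, $\sum\chi^2=A$ and $\sum|\nabla\chi|^2=A'$, where $A,A'>0$ are constants. For $G\in C_c^\infty(-\frac18,\frac18)$, each $G(x_1)\chi(x')$ is the sum of the disjointly supported translates of one function living in a box as required, and
\[
\sum_\chi U(G\chi)=G''+AG'^2+A'G^2.
\]
Fix an even $G_0\ne0$ in $C_c^\infty(-\frac1{16},\frac1{16})$ and let $G_\pm=G_0(\cdot\mp\frac1{16})$. We use $n$ copies of the profile $\varepsilon G_-/n$ and the two profiles $\pm\varepsilon\sqrt t\,G_+$. Their total potential equals $y'+y^2$ with $y=\varepsilon G_-'+\varepsilon^2\zeta$ if
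\[
\zeta'=r_-+tr_+-2\varepsilon G_-'\zeta-\varepsilon^2\zeta^2,\qquad\zeta(-\tfrac18)=0,
\]
where $r_-=(AG_-'^2+A'G_-^2)/n-G_-'^2$ and $r_+=2(AG_+'^2+A'G_+^2)$. Fix $n$ so large that $a:=-\int r_->0$. For $\varepsilon=0$ we have $\zeta(\frac18)=-a+t\int r_+$, which has a simple zero $t_0>0$. So for small $\varepsilon$ there is $t(\varepsilon)$, smooth in $\varepsilon$ and with $t(0)=t_0$, such that $\zeta(\frac18)=0$. By uniqueness for the differential equation, $\zeta$ then vanishes near both endpoints. As $r_\pm$ is even about $\pm\frac1{16}$,
\[
\varepsilon^{-2}\int y=\int\zeta\ \longrightarrow\ -\int x\,(r_-+t_0r_+)\,dx=-\frac a8\qquad(\varepsilon\to0).
\]
By continuity this gives all small $\delta\le0$. Reflection in $x_1$ replaces $y(x_1)$ by $-y(-x_1)$ and gives $\delta>0$.
\end{proof}

\begin{lemma}\label{lem:poincare}
Let $Q$ be a cube and let $P\ge0$ be continuous and not identically zero on $Q$. There is $C=C(Q,P)$ such that for all $\phi\in H^1(Q)$ and all continuous vector fields with $|X|\le1$,
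\[
\int_Q\phi^2\le C\int_Q|\nabla\phi-X\phi|^2+P\phi^2.
\]
\end{lemma}

\begin{proof}
For smooth $\phi$, Gronwall's inequality on the segment from $x'$ to $x$ gives
\[
|\phi(x)|\le C|\phi(x')|+C\int_0^1|\nabla\phi-X\phi|(x'+\tau(x-x'))\,d\tau.
\]
Square this and integrate over $x\in Q$ and over $x'$ in a ball on which $P\ge c$. In the last term use $x'+\tau(x-x')$ as a new variable, in place of $x$ if $\tau\ge\frac12$ and in place of $x'$ otherwise.
\end{proof}

We now prove Proposition~\ref{prop:sim}, in five steps. The construction depends on a large integer $R$, to be fixed in Step~3. Cubes used as index sets are understood to be intersected with $\Z^d$.

\medskip
{\it Step 1: Small blocks.} Let $\Sigma$ be the finite set of values of the steps. A {\it small letter} is a tuple $\alpha=(\alpha_0,\alpha_1,\dots,\alpha_d)\in\{0,1\}\times\Sigma^d$. A field $\alpha(m)$, $m\in\Z^d$, is {\it straight} if $\alpha_i(m)$ depends only on $m_i$, for $i=1,\dots,d$. For $s\in\Sigma$ apply Lemma~\ref{lem:wall} with $\delta=s/R$ and interchange $x_1$ and $x_i$. Call the resulting functions $\varphi_{i,s,k}$ and $y_s$.

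Let $J=3+4d^2|\Sigma|\nu$ and distribute the indices $4,\dots,J$ among the triples $(i,s,k)$, giving $4d$ indices to each. We call $i$ the direction of such an index. Put
\[
M_0=10^{J+2},\qquad z_a=10^a(1,\dots,1).
\]
For integers $n_a$ we have
\begin{equation}\label{eq:sidon}
\sum_{a=1}^Jn_a10^a\equiv0\pmod{M_0},\quad\sum_a|n_a|\le8\quad\Longrightarrow\quad\mbox{all }n_a=0.
\end{equation}
Let $A_\alpha$ consist of $1$ and $2$, of $3$ if $\alpha_0=1$, and of all indices given to the triples $(i,\alpha_i,k)$. The {\it small block} of $\alpha$ is the $0$-$1$ pattern on $[0,M_0)^d$ with ones at the points $z_a$, $a\in A_\alpha$. The {\it code} of a field of small letters is the configuration which has the block of $\alpha(m)$ on $M_0m+[0,M_0)^d$. We call $M_0m$ the {\it corner} of this block. In a code, small blocks occur only with corners in $M_0\Z^d$, because by (\ref{eq:sidon}) the congruence $z_b-z_a\equiv z_2-z_1$ forces $(a,b)=(1,2)$.

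\medskip
{\it Step 2: Walls.} The one at $z_b$ is meant to carry a part of a wall. As all sites have the same single site potential, every other one will carry a displaced copy of that part. We arrange that these copies meet nothing else. For $b\ge4$ let
\[
Z_b=\{10^b-10^a+10^{a'}-10^{b'}:\ 1\le a,a',b'\le J,\ a\ne b,\ b'\ne b\}+M_0\Z.
\]
In these combinations $10^b$ has a positive coefficient, and at most two coefficients are positive. By (\ref{eq:sidon}), no integer lies in more than two of the sets $Z_b$.

Fix $(i,s,k)$ and $l\in[0,M_0)^d$ with $l_i=0$. For each $j\ne i$, the box supporting $\varphi_{i,s,k}(\cdot-l)$ meets at most two of the slabs $|x_j-z|<\frac18$, $z\in\Z$. Thus at most $4(d-1)$ indices $b$ have the property that the box meets such a slab with $j\ne i$ and $z\in Z_b$. Assign $l$ to an index $b$ of $(i,s,k)$ without this property. Let $G_b$ be the sum of the $\varphi_{i,s,k}(\cdot-l)$ over all $l$ assigned to $b$. The summands have disjoint supports. Define
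\[
u^{\rm w}(x)=\sum_{b=4}^JU(G_b)(x+z_b).
\]
If $\sigma$ is the code of a straight field, then
\begin{equation}\label{eq:wallsum}
\sum_n\sigma_nu^{\rm w}(\cdot-n)=\sum_m\sum_{a\in A_{\alpha(m)}}\sum_bU(G_{m,a,b}),
\end{equation}
where $G_{m,a,b}=G_b(\cdot-M_0m-z_a+z_b)$. By Lemma~\ref{lem:wall} and (\ref{eq:add}), the terms with $a=b$ add up to $U(\sum_if_i(x_i))$, where $f_i'(x_i)=\sum_{m_i}y_{\alpha_i(m)}(x_i-M_0m_i)$.

We claim that the $G_{m,a,b}$ with $a\ne b$ have supports disjoint from each other and from those of all $f_j'(x_j)$. If $b$ has direction $i$, then $G_{m,a,b}$ lives in a slab $|x_i-z|<\frac18$ with $z\equiv10^a-10^b$. By (\ref{eq:sidon}) these residues are non-zero and different for different pairs $(a,b)$. For equal pairs and different $m$ we are dealing with different integer translates of one box with sides shorter than $1$. This settles equal directions. For $j\ne i$, the assignment above makes $G_{m,a,b}$ vanish on all slabs $|x_j-z|<\frac18$ with $z\equiv10^{a'}-10^{b'}$ and $b'$ of direction $j$. These contain the supports of $f_j'(x_j)$ and of all $G_{m',a',b'}$ of direction $j$. This proves the claim, and so (\ref{eq:wallsum}) equals $U(F^{\rm w})$ with
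\begin{equation}\label{eq:Fw}
F^{\rm w}=\sum_if_i(x_i)+\sum_m\sum_{a\in A_{\alpha(m)}}\sum_{b\ne a}G_{m,a,b}.
\end{equation}

To treat arbitrary $\sigma\in\{0,1\}^{\Z^d}$, choose $\vartheta\in C_c^\infty(-M_0,M_0)$ whose translates by $M_0\Z$ sum to $1$, and put
\[
Y^\alpha(x)=\sum_iy_{\alpha_i}(x_i)\prod_{j\ne i}\vartheta(x_j)\,e_i+\sum_{a\in A_\alpha}\sum_{b\ne a}\nabla G_b(x-z_a+z_b).
\]
Let $Y_\sigma$ be the sum of $Y^\alpha(\cdot-n)$ over all $(n,\alpha)$ such that the small block of $\alpha$ occurs in $\sigma$ with corner $n$. For the code of a straight field, $Y_\sigma=\nabla F^{\rm w}$. Let
\[
\varrho_\sigma=\sum_n\sigma_nu^{\rm w}(\cdot-n)-\dv Y_\sigma-|Y_\sigma|^2.
\]
Both $u^{\rm w}$ and $Y^\alpha$ are supported in $[-2M_0,2M_0]^d$. So on the cell $n+[-1,0]^d$ the functions $Y_\sigma$ and $\varrho_\sigma$ depend only on the pattern $\sigma(n+\cdot)$ on $W_0=[-4M_0,4M_0]^d$. Let $\cA_0$ consist of the zero pattern and of the restrictions to $W_0$ of all translated codes of straight fields. Then $\varrho_\sigma=0$ on every cell whose pattern is in $\cA_0$. The objects $M_0$, $W_0$ and $\cA_0$ do not depend on $R$. As $R\to\infty$, the functions $u^{\rm w}$, $Y_\sigma$ and $\varrho_\sigma$ tend to zero, uniformly in $x$ and $\sigma$.

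\medskip
{\it Step 3: Large blocks and the choice of $u$.} Fix disjoint balls $B_0,B_1,B_2\subset(-\frac34,-\frac14)^d$. Their integer translates do not meet the support of $Y_\sigma$. Apply Lemma~\ref{lem:penalty} to $W_0$, $\cA_0$, $B_0$ and $\eta/3$, obtaining $q^0_k$, $g^0_\sigma$ and $P^0_\sigma$. Let $C_0$ be the largest constant of Lemma~\ref{lem:poincare} for $Q=[-1,0]^d$ and the non-zero $P^0_\sigma$. Now fix $R\ge10^{|T|+4}$ so large that for all $\sigma$
\begin{equation}\label{eq:R}
|Y_\sigma|\le1,\quad|\varrho_\sigma|\le\frac1{2C_0},\quad\sum_n|u^{\rm w}(\cdot-n)|\le\frac\eta3,\quad(2d)^2(1-p)^{R^d}\le\frac1e,
\end{equation}
and put $M=RM_0$.

Number the letters by $\iota:T\to\{3,\dots,|T|+2\}$. To $t\in T$ we associate the array of small letters $(\alpha_0,s_1(t),\dots,s_d(t))$ on $[0,R)^d$ in which $\alpha_0=1$ exactly at $z_1$, $z_2$ and $z_{\iota(t)}$. Its code is the {\it large block} of $t$, a pattern on $[0,M)^d$. The {\it large code} of a field in $T^{\Z^d}$ is formed from these blocks. By the argument at the end of Step~1, applied once more to $\alpha_0$, large blocks occur in a large code only with corners in $M\Z^d$.

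Let $W_1=[-6M,6M]^d$. Let $\cA_1$ consist of the zero pattern and of the restrictions to $W_1$ of those translated large codes for which the rules hold at all block corners in $[-4M,4M]^d$. Apply Lemma~\ref{lem:penalty} to $W_1$, $\cA_1$, $B_1$ and $\eta/3$, and define
\[
u=u^{\rm w}+\sum_{k\in W_0}q_k^0(\cdot+k)+\sum_{k\in W_1}q_k^1(\cdot+k).
\]
Then $u\in C_c^\infty(\R^d)$ and $\sum_n|u(\cdot-n)|\le\eta$.

\medskip
{\it Step 4: Proof of (a) and (b).} Fix $\sigma\in\{0,1\}^{\Z^d}$. For $j=0,1$ let $g^j$ and $P^j$ be the functions which on each cell $n+[-1,0]^d$ are the translates of those attached by Lemma~\ref{lem:penalty} to the pattern $\sigma(n+\cdot)|_{W_j}$. The three terms of $X=Y_\sigma+\nabla g^0+\nabla g^1$ have disjoint supports. Therefore $|X|\le1$ and
\begin{equation}\label{eq:V}
V_\sigma=\dv X+|X|^2+P^0+P^1+\varrho_\sigma.
\end{equation}
On every cell where $\varrho_\sigma\not\equiv0$ we have $P^0\not\equiv0$. By Lemma~\ref{lem:poincare} and (\ref{eq:R}) it follows that $\int|\varrho_\sigma|\phi^2\le\frac12\int(|\nabla\phi-X\phi|^2+P^0\phi^2)$. With (\ref{eq:square}) we get
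\begin{equation}\label{eq:form}
\langle\phi,H_\sigma\phi\rangle\ge\frac12\int|\nabla\phi-X\phi|^2+\int P^1\phi^2,
\end{equation}
which proves (a).

For (b) let $\sigma$ be the large code of $t$. It is the code of a straight field, so $X=\nabla F$ with $F=F^{\rm w}+g^0+g^1$. The last three terms in (\ref{eq:V}) vanish on $(Ma,Mb)^d$. A large block contains $R$ walls in direction $i$, and $f_i$ changes by $s_i/R$ across each of them. With a suitable additive constant, (\ref{eq:Fw}) gives the bound on $F$.

\medskip
{\it Step 5: Proof of (c).} Call $n\in\Z^d$ a {\it defect} if $\sigma(n+\cdot)|_{W_1}\notin\cA_1$. Call $n$ {\it regular} if it is not a defect, and either this pattern is zero or a large block occurs in $\sigma$ with corner $n$. A {\it cluster} is a connected component of the regular sites, where the neighbors of $n$ are $n\pm Me_i$.

If $n$ is a regular corner, its neighbors are corners too. If $n$ is regular with zero pattern, its neighbors have zero pattern or are defects, because a code has a one in every cube of side $M$. Thus every neighbor of a regular site is regular or a defect, and every cluster becomes a patch, possibly blank, after translation and division by $M$. A site which is neither regular nor a defect lies within distance $M$ of a corner, in the maximum norm. Hence the cubes $Q_n=n+[-2M,2M]^d$, with $n$ regular or a defect, cover $\R^d$.

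For a defect $n$, Lemma~\ref{lem:poincare} gives
\begin{equation}\label{eq:defect}
\int_{Q_n}\phi^2\le C\int_{Q_n}|\nabla\phi-X\phi|^2+P^1\phi^2.
\end{equation}
For regular $n$ let $\psi(n)$ be the mean of $\phi$ over $n+B_2$. By (\ref{eq:straight}), on $n+[-3M,3M]^d$ the configuration $\sigma$ is zero or agrees with a translated code of a straight field. So $X=\nabla F$ on $Q_n$, where $F=0$ on $n+B_2$, $F=s_i(n)$ on $n+Me_i+B_2$, and $|F|\le C$. The Poincar\'e inequality for $\phi e^{-F}$ yields
\begin{equation}\label{eq:regular}
\int_{Q_n}|\phi e^{-F}-\psi(n)|^2\le C\int_{Q_n}|\nabla\phi-X\phi|^2.
\end{equation}
This bounds the terms of $\cE$ on edges joining two regular sites. If an edge joins a regular site $n$ to a defect $n'$, then $n+B_2\subset Q_{n'}$, and we use (\ref{eq:defect}) instead. The cubes $Q_n$ have bounded overlap, so (\ref{eq:form}) gives
\[
\sum_{{\rm clusters}\ \cC}\cE(\psi|_\cC)\le C\langle\phi,H_\sigma\phi\rangle,\qquad\|\phi\|^2\le C\|\psi\|^2+C\langle\phi,H_\sigma\phi\rangle.
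\]
Let $\Omega$ be the union of the balls $n+B_2$ over all $n$ in clusters with more than $v$ sites. Using the hypothesis of (c) on the other clusters, we find
\[
\|\phi\|^2\le C\lambda^{-1}\langle\phi,H_\sigma\phi\rangle+C\int_\Omega\phi^2.
\]
Therefore each normalized eigenfunction of $H^D_{\sigma,\Lambda}$ with eigenvalue at most $c\lambda$ has mass at least $c$ in $\Omega$. The squares of an orthonormal family of such eigenfunctions add up to at most $C\exp(-H^D_{\sigma,\Lambda})(x,x)\le C$. So their number is at most $C|\Omega\cap\Lambda|$.

Finally, let $\sigma$ be Bernoulli distributed. If $n$ is regular, then $\sigma$ vanishes at the $R^d$ sites $n+M_0m$, $m\in[0,R)^d$. For different sites of one cluster these sets are disjoint. There are at most $(2d)^{2k}$ connected sets of $k$ sites containing a given site. By (\ref{eq:R}), a given site lies in a cluster of more than $v$ sites with probability at most $e^{-v}$. Thus $\E|\Omega\cap\Lambda|\le e^{-v}|\Lambda|$, and (c) follows from (\ref{eq:ids}). This completes the proof of Proposition~\ref{prop:sim}.

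\section{Local rules which limit the decay of solutions} \label{sec4}

We fix $0\le\gamma_2\le\gamma_1\le d/2$. By a {\it machine} we mean a deterministic Turing machine working on a tape of $h\ge1$ cells whose first and last cells are marked. It starts in the first cell of the otherwise blank tape, never leaves the tape, and does nothing after it has halted. Let
\[
S=\{2^{3^k}:k\in\N\}.
\]
There is a machine $\cM_0$ which halts if and only if $h\in S$, and then does so in time polynomial in $h$. It computes $\log_2h$ in unary by repeated halving, divides the result repeatedly by three, and loops if one of the tests fails. For $k=1,2$ we choose $\delta_k>0$ and a machine $\cM_k$ with halting time $\tau_k(h)$ as follows:
\[
\begin{array}{lll}
\delta_k=\frac12(d/\gamma_k-1)\log2,&\tau_k(h)=h,&\mbox{if }\gamma_k>0,\\[3pt]
\delta_k=1,&ch^2\le\tau_k(h)\le Ch^2,&\mbox{if }\gamma_k=0.
\end{array}
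\]
In the first case the machine sweeps the tape once. In the second it crosses off one cell per sweep. Put $\Phi_k(h)=\delta_k\tau_k(h)$ and
\[
\Phi(h)=\max\big(\{\Phi_1(h'):h'\le h\}\cup\{\Phi_2(h'):h'\le h,\ h'\in S\}\big).
\]
Since $\gamma_1\le d/2$, we have $e^{2\Phi(h)}\ge2^h$ for large $h$.

A letter has $d$ layers, and each layer has its own rules. In layer $i$ we regard $e=e_i$ as the direction of time and $e'=e_{i+1}$ as the direction of the tape, where $e_{d+1}=e_1$. The layer contains
\begin{itemize}
\item a {\it phase}: ascent, plateau, descent 1 or descent 2, with step $s_i=1$, $0$, $-\delta_1$ or $-\delta_2$, respectively;
\item a mark $\beta\in\{0,1\}$ and a binary digit $b\in\{0,1\}$;
\item a tape cell $\xi$, which records a tape symbol, possible end marks, and the state of the head if the head is present.
\end{itemize}
The plateau uses the machine $\cM_0$, and descent $k$ uses $\cM_k$. We say that $m$ has a {\it carry} if $b(m)=1$ and $b(m+e)=0$. The rules at $m$ are these.

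\begin{itemize}
\item[(R1)] For $j\ne i$ the sites $m\pm e_j$ have the same phase as $m$. From $m$ to $m+e$ the mark $\beta$ is unchanged, and the phase either stays the same, or changes from ascent to plateau, or from plateau to a descent.
\item[(R2)] If the phase changes, then $b(m+e)=0$ and $\xi(m+e)$ is blank. This cell is marked as first, and holds the head of the new machine in its initial state, exactly if $\beta(m)=1$. It is marked as last exactly if $\beta(m+e')=1$. If the phase stays the same and is not the ascent, then $\xi(m+e)$ results from $\xi(m-e')$, $\xi(m)$, $\xi(m+e')$ by one move of the machine. Neighbors beyond an end mark are ignored.
\item[(R3)] Let $m$ be in the plateau. Then $b(m+e)\ne b(m)$ if and only if $\beta(m)=1$ or $m-e'$ has a carry. If $m+e$ is in a descent, then $m$ has a carry. If $m+e$ is in the plateau and $\beta(m+e')=1$, then $m$ has no carry.
\item[(R4)] If $m$ is in the plateau and $m+e$ in descent 2, then a head at $m$ has halted. If $m$ is in a descent, then a head at $m$ has not halted.
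\end{itemize}

The marks cut a plateau into strips. Each strip holds a binary counter, and the plateau ends when the counter overflows. Condition (\ref{eq:straight}) follows from (R1).

\begin{lemma}\label{lem:mesa}
Let $h$ be large and $w=2^h$. Let $k=1$, or let $k=2$ and $h\in S$. Put $\Psi(n)=\min(n,0)-\delta_k\max(n-w,0)$. There is a field of letters with $s_i(m)=\Psi(m_i+1)-\Psi(m_i)$ for which the rules hold whenever $\max_im_i<w+\tau_k(h)$.
\end{lemma}

\begin{proof}
In layer $i$ take the ascent for $m_i<0$, the plateau for $0\le m_i<w$, and descent $k$ for $m_i\ge w$. Let $j\in\{0,\dots,h-1\}$ be the residue of $m_{i+1}$ modulo $h$, and put $\beta=1$ exactly for $j=0$. On the plateau, $b$ is the $j$-th binary digit of $m_i$ and $\xi$ is cell $j$ of $\cM_0$ after $m_i$ moves. On the descent, $\xi$ is cell $j$ of $\cM_k$ after $m_i-w$ moves. All other entries are zero or blank. The rules are immediate, since for large $h\in S$ the machine $\cM_0$ has halted after $w-1$ moves.
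\end{proof}

The next result shows that no patch of comparable volume has substantially lower energy than these examples allow.

\begin{proposition}\label{prop:FK}
There is $C_1$ such that for all large $h$, and all patches with $|\cC|\le2^{dh}h^{-C_1}$,
\[
\cE(\psi)\ge2^{-h}e^{-2\Phi(h)}\|\psi\|^2,\qquad\psi\in\ell^2(\cC).
\]
\end{proposition}

Fix $h$ and a finite patch $\cC$, for the moment not blank. An {\it $i$-run} is a maximal segment in direction $e_i$ of sites of $\cC$ whose layer $i$ is in the plateau. We call it {\it insulated} if
\begin{itemize}
\item it has at most $2^h$ sites,
\item the site preceding it belongs to $\cC$, and
\item it is followed by $n$ consecutive sites of $\cC$ in a descent $k$, with $n\delta_k>\Phi(h)$.
\end{itemize}
An {\it anchor} is a site outside $\cC$ or an endpoint of a run which is not insulated. At anchors $\psi$ will be small. We show that there is always an anchor close to the end of an insulated run.

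\begin{lemma}\label{lem:ridge}
Let $m$ be an endpoint of an insulated $i$-run with $w$ sites.

(a) Each of the sites $m\pm e_{i+1}$ is an anchor, or else the translate of the run by $\pm e_{i+1}$ is again an insulated $i$-run.

(b) If $r>\log_2w$ is an integer, one of the sites $m+je_{i+1}$, $|j|\le r$, is an anchor.
\end{lemma}

\begin{proof}
Use coordinates $(n,j)$ along $e=e_i$ and $e'=e_{i+1}$ in which the run is $0\le n<w$, $j=0$. By (R1), the phases for $-1\le n\le w$ are the same in the rows $j=\pm1$ as in row $0$: ascent at $-1$, a descent at $w$, and plateau in between. If $m\pm e'$ is not an anchor, it is therefore an endpoint of an insulated $i$-run. The sites before and after this run belong to $\cC$, so the run fills $0\le n<w$. This proves (a).

Suppose that (b) fails. By (a), all rows $|j|\le r$ contain an insulated run at $0\le n<w$. In particular the rules hold on $[-1,w]\times[-r,r]$. The mark is constant along each row, and $b(0,j)=b(w,j)=0$. Let $\nu_j$ be the number of carries in row $j$ for $0\le n<w$. The digit in this row changes $2\nu_j\le w$ times. By (R3) we have $\nu_j\ge1$ and, for $j>-r$,
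\[
2\nu_j=w\ \mbox{ if row $j$ is marked},\qquad2\nu_j=\nu_{j-1}\ \mbox{ otherwise}.
\]
As $2^r>w$, each of the ranges $-r<j\le0$ and $0<j\le r$ contains a marked row. Let $j_0\le0<j_1$ be consecutive marked rows and $h'=j_1-j_0$. Then $\nu_{j_1-1}=w2^{-h'}$, while (R3) gives $\nu_{j_1-1}=1$. Thus $w=2^{h'}$ and $h'\le h$.

By (R2), the rows $j_0\le j<j_1$ show the computation of $\cM_0$ on a tape of length $h'$. All of them continue with the same descent $k$. If $k=2$, then (R4) gives $h'\in S$. In either case $\Phi_k(h')\le\Phi(h)$. At $n=w$ the machine $\cM_k$ starts on the same rows. If the rectangle $[w,w+\tau_k(h')]\times[j_0,j_1)$ were contained in $\cC$, its last column would hold a halted head, contrary to (R4). So one of these runs is followed by at most $\tau_k(h')$ consecutive sites of $\cC$. It is not insulated, which is a contradiction.
\end{proof}

We assign the {\it gain} $s_i(m)$ to the move from $m$ to $m+e_i$, and the gain $-s_i(m)$ to the reverse move. For a lattice path from $m$ to $m'$, let $G_+$ be the sum of the positive gains and $-G_-$ the sum of the negative gains. Iterating the definition of $D_i\psi$ gives
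\begin{equation}\label{eq:path}
|\psi(m)|\le e^{G_--G_+}|\psi(m')|+Ce^{G_-}\sum_{\rm path}|D\psi|.
\end{equation}
Call $m\in\cC$ {\it sloped} if $s_i(m)\ne0$ for some $i$.

\begin{lemma}\label{lem:escape}
From every sloped site there is a path with at most $Ch$ moves and $G_-\le C\log h$, which ends at an anchor or has $G_+\ge h$.
\end{lemma}

\begin{proof}
We stop the path described below as soon as it reaches an anchor or $G_+\ge h$. Until then it stays in $\cC$. To {\it climb} in direction $i$ means to move by $e_i$ while layer $i$ is in the ascent, and by $-e_i$ while it is in a descent. By (R1), all these moves, except possibly a last one of gain $0$, have gain at least $\min(1,\delta_1,\delta_2)$. So climbing takes at most $Ch$ moves.

Start by climbing in a direction $i$ with $s_i(m)\ne0$. If the path has not stopped, we arrive at an endpoint of an insulated $i$-run. Next climb in direction $j=i+1$, until we are on a $j$-run. By Lemma~\ref{lem:ridge}(a) we are still at an endpoint of an insulated $i$-run.

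Suppose that the $j$-run has at least $2h+3$ sites, and choose $2h+3$ consecutive ones including the present site. One of them is an anchor. Indeed, otherwise all of them would be endpoints of insulated $i$-runs by Lemma~\ref{lem:ridge}(a), and the middle one would contradict Lemma~\ref{lem:ridge}(b) with $r=h+1$. We reach this anchor along the $j$-run, with gain $0$.

If the $j$-run has at most $2h+2$ sites, we walk to one of its endpoints, again with gain $0$. Unless this is an anchor, the $j$-run is insulated. Then Lemma~\ref{lem:ridge}(b) provides an anchor within $\log_2(2h+2)+1$ further moves. Only these last moves contribute to $G_-$.
\end{proof}

We can now prove Proposition~\ref{prop:FK}. Put $\ell=2^h$ and
\[
\cR=e^{2\Phi(h)}\cE(\psi)+\ell^{-1}\|\psi\|^2,
\]
and recall that $\ell\le e^{2\Phi(h)}$. We first show that
\begin{equation}\label{eq:anchors}
\sum_{m\ {\rm anchor}}\psi(m)^2\le C\cR.
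\end{equation}
Let $m$ be an endpoint of a run which is not insulated. If the run has more than $\ell$ sites, we compare $\psi(m)$ with its values at the nearest $\ell$ of them and get $\psi(m)^2\le2\ell^{-1}\sum\psi^2+2\ell\sum(D\psi)^2$, with sums along the run. If it has at most $\ell$ sites and is preceded by a site outside $\cC$, then $\psi(m)^2\le\ell\sum(D\psi)^2$, where the sum includes the incoming edge. In the remaining case the run has at most $\ell$ sites and is followed by exactly $n\ge0$ consecutive sites $m_1,\dots,m_n$ of $\cC$, with $n\delta_k\le\Phi(h)$. Then
\[
|\psi(m)|\le\sum_{m'\in{\rm run}}|D_i\psi(m')|+\sum_{a=1}^ne^{a\delta_k}|D_i\psi(m_a)|,
\]
and hence $\psi(m)^2\le(\ell+Ce^{2\Phi(h)})\sum(D\psi)^2$. Different runs in the same direction use different sites and edges, which gives (\ref{eq:anchors}).

Next we count paths, as in \cite{DS}. Apply (\ref{eq:path}) to the paths of Lemma~\ref{lem:escape}, square and sum. We have $e^{G_-}\le h^C$, and each site or edge is used by at most $Ch^d$ paths. For a path not ending at an anchor, $e^{-2G_+}\le\ell^{-1}$. Together with (\ref{eq:anchors}) this yields
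\begin{equation}\label{eq:sloped}
\sum_{m\ {\rm sloped}}\psi(m)^2\le h^C\cR.
\end{equation}
For blank patches (\ref{eq:sloped}) is trivial, so they are included from here on. Since
\begin{align*}
|\psi(m+e_i)^2-\psi(m)^2|\le{}&|D_i\psi(m)|\,\big(|\psi(m+e_i)|+e^{s_i(m)}|\psi(m)|\big)\\
&+|e^{2s_i(m)}-1|\,\psi(m)^2
\end{align*}
and $\cE(\psi)^{1/2}\|\psi\|\le\cR$, the sum of the left hand side over all edges is at most $h^C\cR$. By the Loomis--Whitney inequality \cite{LW}, a finite set $A\subset\Z^d$ has at least $|A|^{1-1/d}$ boundary edges. For $A\subset\cC$ this is at least $|\cC|^{-1/d}|A|$. Integrating over the sets $A=\{\psi^2>t\}$, $t>0$, we conclude that
\[
|\cC|^{-1/d}\|\psi\|^2\le h^C\big(e^{2\Phi(h)}\cE(\psi)+\ell^{-1}\|\psi\|^2\big).
\]
If $|\cC|^{1/d}\le\frac12\ell h^{-C}$, this gives $e^{2\Phi(h)}\cE(\psi)\ge\ell^{-1}\|\psi\|^2$, and Proposition~\ref{prop:FK} is proven.

\section{Proof of Theorems~\ref{thm1} and \ref{thm2}} \label{sec5}

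Both proofs use the following consequence of (\ref{eq:mu}) and (\ref{eq:ids}). Suppose that $H^D_{\sigma,\Lambda}$ has an eigenvalue at most $E$ for some $\sigma\in\{0,1\}^{\Z^d}$. Then, for $0<\varepsilon\le\frac12$,
\begin{equation}\label{eq:lowergen}
N(E+\varepsilon)\ge\exp(-C|\Lambda|\,|\log\varepsilon|).
\end{equation}
Indeed, $|V_\omega-V_\sigma|\le\varepsilon$ on $\Lambda$ as soon as $|\omega_n-\sigma_n|\le c\varepsilon$ at the at most $C|\Lambda|$ sites which influence $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
An eigenvalue at the bottom of the spectrum is simple, and a fixed energy is almost surely not an eigenvalue of finite multiplicity of an ergodic operator \cite{PF}. Thus $N$ has no jump at $E_0$. So $N(E)\to0$ as $E\downarrow E_0$, and $\liminf\gamma(E)\ge0$.

Given a small $\varepsilon>0$, there are $\omega\in[0,1]^{\Z^d}$ and $\phi\in C_c^\infty(\R^d)$ with Rayleigh quotient below $E_0+\varepsilon$. Take smooth $\chi_j$ supported in integer cubes of side at most $C\varepsilon^{-1/2}$, with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le\varepsilon$. Since
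\[
\sum_j\langle\chi_j\phi,H_\omega\chi_j\phi\rangle=\langle\phi,H_\omega\phi\rangle+\sum_j\|\phi\nabla\chi_j\|^2,
\]
one of the functions $\chi_j\phi$ has Rayleigh quotient below $E_0+2\varepsilon$. The quotient is affine in the couplings, so this remains true for some $\sigma\in\{0,1\}^{\Z^d}$ in place of $\omega$. Now (\ref{eq:lowergen}) gives $N(E_0+3\varepsilon)\ge\exp(-C\varepsilon^{-d/2}|\log\varepsilon|)$, and so $\limsup\gamma(E)\le d/2$.

It remains to show that each $\gamma_*$ strictly between the lower and the upper limit is a limit point. There are $E'<E''$ arbitrarily close to $E_0$ with $\gamma(E')<\gamma_*<\gamma(E'')$. Let $E_*$ be the supremum of the $E\in[E',E'']$ with $\gamma(E)\le\gamma_*$. The numerator in (\ref{eq:gamma}) is non-increasing and the denominator is continuous. Approaching $E_*$ from the left gives $\gamma(E_*)\le\gamma_*$, so that $E_*<E''$. Approaching it from the right gives $\gamma(E_*)\ge\gamma_*$.
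\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We may assume $\eta<1$. Let $p\in(0,1)$ be the mean of $\mu$, and let $u$ be given by Proposition~\ref{prop:sim} for the rule system of Section~\ref{sec4}.

We begin with the upper bound on the IDS. Given $\omega$, let $\sigma_n\in\{0,1\}$ be independent with means $\omega_n$. Then $H_\omega=\E(H_\sigma\,|\,\omega)\ge0$, and without conditioning the $\sigma_n$ are independent Bernoulli variables with mean $p$. By the variational principle, $\tr(2E-H^D_{\omega,\Lambda})_+$ is a supremum of affine functions of $\omega$, and hence convex. Jensen's inequality and $H_\sigma\ge0$ give, for $E>0$,
\[
E\cdot\E\tr\chi_{(-\infty,E]}(H^D_{\omega,\Lambda})\le\E\tr(2E-H^D_{\sigma,\Lambda})_+\le2E\cdot\E\tr\chi_{(-\infty,2E]}(H^D_{\sigma,\Lambda}).
\]
Thus $N(E)\le2N_p(2E)$. By Propositions~\ref{prop:sim}(c) and \ref{prop:FK}, for all large $h$,
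\begin{equation}\label{eq:upper}
N\big(c\,2^{-h}e^{-2\Phi(h)}\big)\le C\exp(-2^{dh}h^{-C_1}).
\end{equation}

For the lower bound take $h$, $k$, $w$ and $\Psi$ as in Lemma~\ref{lem:mesa}, and apply Proposition~\ref{prop:sim}(b) with $a=-w$ and $b=w+\tau_k(h)-5$. On $\Lambda=(Ma,Mb)^d$ we use the test function $\phi=\chi e^F$, where $\chi(x)=\min(1,{\rm dist}(x,\partial\Lambda))$. The plateau contributes $\|\phi\|^2\ge cw^d$. As $\sum_ne^{2\Psi(n)}\le Cw$, formula (\ref{eq:square}) gives
\[
\langle\phi,H_\sigma\phi\rangle=\int_\Lambda|\nabla\chi|^2e^{2F}\le Cw^{d-1}\big(e^{-2w}+e^{-2\Phi_k(h)}\big).
\]
For large $h$ we have $\Phi_k(h)\le Ch^2\le w$. So $H^D_{\sigma,\Lambda}$ has an eigenvalue at most $C\varepsilon$, where $\varepsilon=2^{-h}e^{-2\Phi_k(h)}$. By (\ref{eq:lowergen}),
\begin{equation}\label{eq:lower}
N\big(C2^{-h}e^{-2\Phi_k(h)}\big)\ge\exp(-Ch^22^{dh}).
\end{equation}
This holds for all large $h$ if $k=1$, and for all large $h\in S$ if $k=2$. In particular, $E_0=0$.

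If $\gamma_k>0$, then by the choice of $\delta_k$
\[
2^{-h}e^{-2\Phi_k(h)}=2^{-dh/\gamma_k}.
\]
If $\gamma_k=0$, the left hand side is eventually smaller than $2^{-dh/\gamma}$ for every $\gamma>0$. Since $N$ is monotone, bounds along a full geometric sequence of energies extend to all small energies. So (\ref{eq:lower}) with $k=1$ gives $\limsup\gamma(E)\le\gamma_1$, and with $k=2$ it gives $\liminf\gamma(E)\le\gamma_2$.

By Theorem~\ref{thm1}, the reverse inequalities need proof only if the exponent in question is positive. If $\gamma_2>0$, then $\delta_1\le\delta_2$ and $\Phi(h)\le\Phi_2(h)$ for all $h$. Hence (\ref{eq:upper}) gives $\liminf\gamma(E)\ge\gamma_2$. If $\gamma_1>0$, consider large $h$ with $h+1\in S$. The elements of $S$ up to $h$ are at most $(h+1)^{1/3}$, and on them $\Phi_2\le Ch^{2/3}$. Thus $\Phi(h)=\Phi_1(h)$ for these $h$, and (\ref{eq:upper}) gives $\limsup\gamma(E)\ge\gamma_1$. By Theorem~\ref{thm1} we conclude that $\cL(u,\mu)=[\gamma_2,\gamma_1]$.
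\end{proof}

\section{Concluding remarks} \label{sec6}

Theorems~\ref{thm1} and \ref{thm2} describe the class of all compactly supported single site potentials. They leave several more specific questions open.

(i) Our potentials extend over many unit cells, and no symmetry is imposed on them. We do not know which exponents occur if $u$ is supported in a single cell. In particular, Theorem~\ref{thm2} does not conflict with the expectation in \cite{KN2} that the bound $1/2$ can be improved to $d/2$ under the symmetry assumptions made there.

(ii) The second dimension provides the tape for the counters and machines in Section~\ref{sec4}. Our construction says nothing about $d=1$, where it would be interesting to know if $\cL(u,\mu)$ can differ from $\{0\}$ and $\{1/2\}$.

(iii) The equalities in Lemmas~\ref{lem:penalty} and \ref{lem:wall} are exact and may be destroyed by a small change of $u$. It remains possible that the exponent is $d/2$ for generic $u$.

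(iv) We have not studied the spectral type. For $\gamma_2>0$ the IDS of our models is stretched exponentially small near $E_0$, which is the kind of decay used to start a multiscale analysis. For $\gamma_2=0$ no such bound holds, even with uniformly distributed couplings. A proof of localization near $E_0$ which covers all sign-indefinite $u$ therefore cannot rely on Lifshitz tails with a positive exponent.

\end{document}
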